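# On the stable reconstruction of sparse signals with an optimal number of measurements

Claude

*Autonomous unpublished manuscript*

## Abstract

*Suppose that $\mathbf x\in\mathbb R^N$ has at most $K$ nonzero entries and that we observe $\mathbf y=A\mathbf x+\mathbf e$, where $A$ has $M$ rows. Determining every such $\mathbf x$ requires $M\ge2K$. Vandermonde matrices reach this limit but amplify noise exponentially in $K$, while $\ell_1$ minimization is stable but needs on the order of $K\log(N/K)$ rows. We construct matrices with $M\le(2+\epsilon)K$ and a polynomial-time decoder that recovers all $K$-sparse signals, with noise amplification $\exp(\mathrm{poly}(\epsilon^{-1}\log(N/K)))$. No block structure, sign constraint or prior is assumed. When $K/N$ is fixed, the amplification is a constant, the matrices can be made explicit, and each bit of accuracy costs linear time. In that regime we also show that $(1+\epsilon)K$ measurements suffice to compute a list of constant size that approximates every sparse solution. Both factors, $2$ and $1$, are optimal.*

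## 1. Introduction

We wish to reconstruct a vector $\mathbf x\in\mathbb R^N$ that is $K$-sparse, or nearly so, from

$$\mathbf y=A\mathbf x+\mathbf e,\qquad A\in\mathbb R^{M\times N}.\tag{1}$$

The signal and the noise are arbitrary and may depend on $A$. We normalize $A$ to have operator norm at most one, so that scaling cannot remove the noise. We write $\sigma_K(\mathbf x)_p$ for the $\ell_p$ distance from $\mathbf x$ to the $K$-sparse vectors.

Put $\alpha=M/N<1$ and $\beta=K/N$. Since any $M+1$ columns of $A$ are dependent, there are two limits. If $\beta>\alpha/2$, two $K$-sparse vectors have the same measurements. If $\beta>\alpha$, a whole line of them does. This paper asks whether these limits can be approached by an algorithm that is efficient, stable under noise, and correct for all signals.

### 1.1. Prior work

Without noise, $2K$ Vandermonde measurements can be decoded by Prony's method [2, Section 2.2]. Such matrices are exponentially ill-conditioned on clustered supports (see [3]). Kabatiansky, Vlăduţ and Tavernier [4] note that their stability degenerates at a fixed rate, and pose the problem of finding better real codes. Zarucha and Jung [5] discuss the same gap and treat nonnegative signals, again with Vandermonde matrices.

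Minimizing the $\ell_1$ norm is stable [6], but it needs $M=\Omega(K\log(N/K))$ for every choice of $A$ [7]. For Gaussian matrices its threshold for recovering all signals is about $\beta=0.239$ even as $\alpha\to1$ [8]. Stojnic, Parvaresh and Hassibi [1] asked for robust and efficient recovery from an optimal number of measurements. They obtained it, with Gaussian matrices, when the nonzero entries form long blocks and $\alpha$ is close to one. Spatial coupling [9, 10] reaches $\beta=\alpha$ for a random signal drawn from a known prior independently of $A$.

Over finite fields, the expander construction of Alon, Edmonds and Luby gives codes that approach the Singleton bound [11, 12] and can be list decoded up to capacity [13, 14]. It bundles many coordinates into one symbol, so its real analogue again requires block sparsity. The recent list decoder for Reed–Solomon codes [15] works with exact symbols.

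### 1.2. Our main result

Both limits can be approached stably, for unstructured signals and for every $\alpha$. Running times count arithmetic operations, square roots and comparisons.

**Theorem 1.** *There is an absolute constant $c$ with the following property. Let $1\le K\le N/2$, $0<\epsilon\le1$ and $\lambda=\epsilon^{-1}\log_2(2N/K)$. A randomized polynomial-time construction gives a matrix $A$ with $M\le(2+\epsilon)K$ and a deterministic decoder for which the following holds with probability at least $1-\frac12\exp(-K/\lambda^c)$. We have $\|A\|_{2\to2}\le1$, and for all $\mathbf x$, $\mathbf e$ and $n\ge1$ the decoder computes from (1), in $nN^{O(1)}$ operations, a vector $\hat{\mathbf x}$ with*

$$\|\hat{\mathbf x}-\mathbf x\|_2\le\exp(\lambda^c)\left(\sigma_K(\mathbf x)_2+\|\mathbf e\|_2+2^{-n}\|\mathbf y\|_2\right).$$

The exponent in the running time does not depend on $\epsilon$. In the proportional regime of [1], no randomness is needed.

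**Theorem 2.** *Fix $0<2\beta<\alpha<1$ and let $K=\lfloor\beta N\rfloor$. For large $N$ one can construct, in deterministic polynomial time, a matrix $A$ with $M\le\alpha N$, $\|A\|_{1\to1}\le1$ and $O(N)$ nonzero entries, and a decoder with the following property. For all $\mathbf x$, $\mathbf e$ and $n\ge1$ it uses $O(nN)$ operations and achieves*

$$\|\hat{\mathbf x}-\mathbf x\|_1\le C(\alpha,\beta)\left(\sigma_K(\mathbf x)_1+\|\mathbf e\|_1+2^{-n}\|\mathbf y\|_1\right).$$

The null-space of $A$ is therefore a real code, of rate arbitrarily close to the Singleton bound $1-2\beta$, that stably corrects any $\beta N$ gross errors.

**Theorem 3.** *Fix $0<\beta<\alpha<1$ and let $K=\lfloor\beta N\rfloor$. For large $N$ one can construct, in deterministic polynomial time, a matrix $A$ with $M\le\alpha N$ and $\|A\|_{1\to1}\le1$ that has the following property. Given $\mathbf y$ and $\nu>0$, one can compute at most $C(\alpha,\beta)$ vectors, in $N^{O(1)}\log(2+\|\mathbf y\|_1/\nu)$ operations, such that every $\mathbf x$ with*

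$$\sigma_K(\mathbf x)_1+\|A\mathbf x-\mathbf y\|_1\le\nu$$

*is within $\ell_1$ distance $C(\alpha,\beta)\nu$ of one of them.*

To our knowledge, no earlier efficient method approaches either limit for all signals with a stability constant independent of the dimension.

**Remark.** The amplification in Theorem 1 must depend on both $N/K$ and $\epsilon$. Suppose that some decoder has error at most $C\|\mathbf e\|_2$ on $K$-sparse signals. Project the columns of $A$ orthogonally to the first $2K-1$ of them, which are independent. The squared norms of the projections sum to at most $M-2K+1$. Hence some $2K$-sparse unit vector $\mathbf x-\mathbf x'$ has $\|A(\mathbf x-\mathbf x')\|_2^2\le(M-2K+1)/(N-2K+1)$, with $\mathbf x$ and $\mathbf x'$ both $K$-sparse. Decoding $A(\mathbf x+\mathbf x')/2$ gives $C^2\ge(N-2K+1)/(\epsilon K+1)$.

Our matrices have the form $A=WT$. The main idea is that a change of basis $T$ can create the block structure that [1] assumes. Multiply the $a$-th moment of a $k$-sparse vector by $t^a$, with $t$ small. Then all entries after the first $k$ are negligible, wherever the support lies. An expander matrix $W$ can compress such prefixes almost without loss. The decoder alternates between the two structures and halves its error in each round.

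Several ingredients have classical sources. Lemma 4 is a noisy form of Berlekamp–Massey prediction [16]. The tree of moments in Section 2 resembles Alpert's multiwavelets [17], and measuring blocks by prefix length goes back to [18]. The matrix $W$ follows [11, 12], and the treatment of local lists in Section 5 adapts an idea of [13, 14].

## 2. Reduction to block-sparse signals

Sequences are indexed from $0$, and $\Delta_t=\mathrm{diag}(1,t,t^2,\dots)$. For $z\in\mathbb R^n$ and a polynomial $P(\zeta)=\sum_bP_b\zeta^b$ of degree $k$, define

$$(P\circ z)_a=\sum_bP_bz_{a+b},\qquad0\le a<n-k.$$

Then $(PQ)\circ z=P\circ(Q\circ z)$. We say that $P$ *annihilates* $z$ if $P\circ z=0$; this is vacuous when $k\ge n$. For monic $P$, put $|P|_*=\sum_{b<k}|P_b|$. If all roots of $P$ have modulus at most $\tau\le1/k$, then $|P|_*\le(1+\tau)^k-1\le2k\tau$.

**Lemma 4.** *Let $\eta>0$ and $0<\delta\le(2n)^{-1/2}$. Given $\tilde z\in\mathbb R^n$ and a monic $Q$ of degree $q\le n$ with $|Q|_*\le\delta$, one can compute in polynomial time an integer $\kappa\ge0$ and a vector $\hat z$ with the following property. Suppose that $\|z-\tilde z\|_\infty\le\eta$ and that $QP$ annihilates $z$, where $P$ is monic of degree $k\le n-q$ and $|P|_*\le\delta$. Then $\kappa\le k$, and*

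$$|\hat z_a-z_a|\le15\sqrt n\,\delta\eta\qquad\text{for }a\ge q+k+\kappa.$$

*Proof.* Put $w=Q\circ z$ and $\tilde w=Q\circ\tilde z$, so that $\|w-\tilde w\|_\infty\le2\eta$. Using least squares, find a monic $R$ of the smallest degree $\kappa$ for which

$$\delta^{-2}\sum_{b<\kappa}R_b^2+(16n\eta^2)^{-1}\|R\circ\tilde w\|_2^2\le2.$$

The polynomial $\zeta^{n-q}$ always qualifies. So does $P$, and hence $\kappa\le k$.

We have $|R|_*\le\sqrt{2n}\,\delta\le1$ and $\|R\circ w\|_\infty\le\sqrt{32n}\,\eta+4\eta\le10\sqrt n\,\eta$. Since $P$ annihilates $R\circ w$, the entries of $R\circ w$ from position $k$ on are at most $10\sqrt n\,\delta\eta$ in modulus.

Let $U=QR$ and $u=q+\kappa$, so that $|U|_*\le3\sqrt{2n}\,\delta$. Set $\hat z_a=\tilde z_a$ for $a<u$, and $\hat z_a=-\sum_{b<u}U_b\tilde z_{a-u+b}$ for $a\ge u$. In the second case,

$$z_a-\hat z_a=(R\circ w)_{a-u}+\sum_{b<u}U_b(\tilde z-z)_{a-u+b},$$

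and the bound follows. ∎

We now combine such predictions along a binary tree. The tree keeps all recurrences short, which is why the amplification is quasi-polynomial in $N/K$.

**Theorem 5.** *Let $m\ge2$ be even, $h\ge1$, $d=2^hm$ and $0<\delta<1$. View $\mathbb R^d$ as $2^h$ blocks of length $m$. There is an explicit invertible $d\times d$ matrix $T$ with*

$$\|T^{\pm1}\|_{\infty\to\infty}\le\exp\left((mh\log(2/\delta))^{O(1)}\right)$$

*and a predictor running in time $d^{O(1)}$ with the following property. Given $\tilde z$ and $\eta>0$, it returns $\hat z$ and an integer $q_b\in[0,m]$ for each block $b$. If $x$ is $k$-sparse and $\|\tilde z-Tx\|_\infty\le\eta$, then there are integers $s_b\in[q_b,m]$ such that:*

- *(a) $|\hat z-Tx|\le\delta\eta$ at all positions $a\ge s_b$ of block $b$;*
- *(b) $\sum_b(2s_b-q_b)\le2k$;*
- *(c) at most $1+2hk/m$ of the $s_b$ are nonzero.*

We call the positions $a<q_b$ *erasures* and give them cost one. The positions $q_b\le a<s_b$, which the decoder does not know, are *errors* and have cost two. Thus (b) says that the total cost is at most $2k$.

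*Proof.* **The matrix.** Take a complete binary tree of depth $h$ with $m$ coordinates at each leaf. Let $I_v$ be the set of coordinates below the node $v$, and write $v_-,v_+$ for its children. At a leaf, let $\theta_v(j)$, $j\in I_v$, run through $1/m,2/m,\dots,1$. At an internal node put

$$\theta_v(j)=\pm1+\rho\,\theta_{v_\pm}(j),\qquad j\in I_{v_\pm},$$

where $\rho\le1/2$ is fixed below. Then $|\theta_v(j)|\le2$. Define $\mu_v\in\mathbb R^m$ by $\mu_{v,a}=\sum_{j\in I_v}x_j\theta_v(j)^a$.

For $f,g\in\mathbb R^m$ let

$$H(f,g)_a=\sum_{b<m}\binom ab\left((-1)^{a-b}f_b+g_b\right),\qquad0\le a<2m.$$

For every polynomial $F$ of degree less than $2m$,

$$\sum_aF_aH(f,g)_a=\sum_{b<m}\frac{f_bF^{(b)}(-1)+g_bF^{(b)}(1)}{b!}.\tag{2}$$

By Hermite interpolation, $H$ is invertible. Its entries are integers of modulus at most $4^m$, so Cramer's rule gives $\|H^{\pm1}\|_{\infty\to\infty}\le\Lambda:=(2m4^m)^{2m}$. Set

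$$t=\frac{\delta}{200m^2},\qquad\vartheta=\Lambda t^{-2m},\qquad\rho=\frac{t}{60m^2\Lambda\vartheta},\qquad\omega=\frac{\rho^m}{\vartheta}.$$

For an internal node let $u_v=H(\Delta_\rho\mu_{v_-},\Delta_\rho\mu_{v_+})$. By the binomial theorem, the first $m$ entries of $u_v$ equal $\mu_v$. The blocks of $Tx$ are:

- the vector $\Delta_\rho\mu_{\rm root}$;
- for each internal node $v$ of depth $i$, the last $m$ entries of $\omega^{i+1}\Delta_tu_v$.

Put $\eta_i=\eta\omega^{-i}$. We claim that $\|Tx\|_\infty\le\eta$ implies, at every node of depth $i$,

$$\|\Delta_\rho\mu_v\|_\infty\le\vartheta\eta_i,\qquad\|\Delta_tu_v\|_\infty\le\eta_{i+1}\quad(v\text{ internal}).\tag{3}$$

The first bound holds at the root. At any internal node it gives the second bound for the first $m$ entries, since $\rho^{-m}\vartheta\eta_i=\eta_{i+1}$. The last $m$ entries are read from $Tx$. Applying $H^{-1}\Delta_t^{-1}$ then gives the first bound at both children, which proves (3).

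At the leaves, $x$ is recovered by inverting an $m\times m$ Vandermonde matrix, at a cost of a factor $(2m)^{O(m)}$. This proves that $T$ is invertible and bounds $T^{-1}$. The bound on $T$ is immediate.

**The predictor.** Compute the vectors $\tilde\mu_v,\tilde u_v$ belonging to $T^{-1}\tilde z$. By linearity, their errors satisfy (3). Let $k_v$ be the number of nonzero entries of $x$ in $I_v$.

If $k_v\le m$, then $\Delta_\rho\mu_v$ is annihilated by the product of the factors $\zeta-\rho\theta_v(j)$ over those entries. Otherwise we use the vacuous annihilator $\zeta^m$. Apply Lemma 4 to $\Delta_\rho\tilde\mu_v$ with $Q=1$, coefficient bound $4m\rho$ and tolerance $\vartheta\eta_i$. We obtain $\kappa_v\le k_v$ and $\hat f_v$ with

$$|(\hat f_v-\Delta_\rho\mu_v)_a|\le t\eta_i/\Lambda\qquad\text{for }a\ge k_v+\kappa_v.\tag{4}$$

Going up from the leaves, we shall compute even integers $q'_v\le2k_v$, with $q'_v=0$ at the leaves. Given $q'_v$, define

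$$q_v=\min\{m,\max(q'_v,2\kappa_v)\},\qquad s_v=\min\{m,k_v+q_v/2\},$$

$$g_v=2s_v-q_v=\min\{2m-q_v,\,2k_v\}.$$

The predictor knows $q_v$, while $s_v$ and $g_v$ appear only in the analysis. Since $q_v\le2k_v$, we have $q_v\le s_v$. Moreover (4) holds for all $a\ge s_v$, because either $q_v\ge2\kappa_v$ or $q_v=s_v=m$.

Let $v$ be internal of depth $i$, and use the subscripts $\pm$ for its children. Let $f_\pm$ be $\Delta_\rho\mu_\pm-\hat f_\pm$ with the entries from position $s_\pm$ on replaced by zero. Put

$$w=\Delta_tH(f_-,f_+),\qquad\tilde w=\Delta_t\left(\tilde u_v-H(\hat f_-,\hat f_+)\right).$$

By (4),

$$\|\Delta_tu_v-\Delta_tH(\hat f_-,\hat f_+)-w\|_\infty\le t\eta_{i+1},\tag{5}$$

and therefore $\|w-\tilde w\|_\infty\le2\eta_{i+1}$. By (2), $w$ is annihilated by $(\zeta+t)^{s_-}(\zeta-t)^{s_+}$. Apply Lemma 4 to $\tilde w$ with the known factor $Q=(\zeta+t)^{q_-}(\zeta-t)^{q_+}$ and coefficient bound $4mt$. It returns $\hat w$ and $\kappa\le s_-+s_+-q_--q_+$. Set

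$$q'_v=q_-+q_++2\kappa,\qquad s'_v=s_-+s_++\kappa.$$

Then $q'_v$ is even, and

$$q'_v\le s'_v\le2s'_v-q'_v=g_-+g_+\le2k_v,\tag{6}$$

as the induction requires.

By Lemma 4 and (5), the vector $\hat w+\Delta_tH(\hat f_-,\hat f_+)$ predicts $\Delta_tu_v$ to within $200m^2t\eta_{i+1}=\delta\eta_{i+1}$ from position $s'_v$ on. Its last $m$ entries, multiplied by $\omega^{i+1}$, form the block $b$ of $\hat z$ belonging to $v$. We let $q_b$ and $s_b$ be $q'_v-m$ and $s'_v-m$, truncated to $[0,m]$. For the remaining block we use $\hat f_{\rm root}$, $q_{\rm root}$ and $s_{\rm root}$. This proves (a).

**The cost.** Give cost one to the positions below $q'_v$ and cost two to those in $[q'_v,s'_v)$. By (6) the total is $g_-+g_+$. We claim that the first $m$ positions account for at least $g_v$.

If $s'_v\ge m$, they cost $2m-\min(q'_v,m)\ge2m-q_v\ge g_v$. If $s'_v<m$, then $s_\pm<m$, so $g_\pm=2k_\pm$, and they cost $2k_v\ge g_v$.

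The block belonging to $v$ therefore costs at most $g_-+g_+-g_v$. Summing over the internal nodes and adding $g_{\rm root}$ leaves $\sum_{\rm leaves}g_v\le2k$. This is (b).

Finally, if the block belonging to $v$ has $s_b>0$, then $s'_v>m$, and (6) gives $k_v>m/2$. Each depth has at most $2k/m$ such nodes, which proves (c). ∎

## 3. Construction and analysis of the outer matrix

We prove Theorems 1 and 2 together. In this section and the next, $\|\cdot\|$ is the $\ell_p$ norm, with $p=2$ for Theorem 1 and $p=1$ for Theorem 2. A quantity is *moderate* if it is at most $\exp(\lambda^{O(1)})$ in the first case, and bounded in terms of $\alpha,\beta$ in the second.

After decreasing $\epsilon$, it suffices to use $(2+8\epsilon)K$ rows, where $1/\epsilon\ge8$ is an integer. For Theorem 2 we choose $\epsilon$ with $(2+8\epsilon)\beta\le\alpha$. Put $h=\lceil\log_2(2N/K)\rceil\ge2$. For now we assume that

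$$K=Lm,\qquad N=2^hK=Ld,\qquad d=2^hm,\tag{7}$$

where $m$ is chosen below. Section 4 removes this assumption.

We need two decoders. The first is optimal in the number of rows, and we use it only on short vectors. Its proof is in Appendix A.

**Lemma 6.** *Let $1\le D\le d$ and $V=((j/d)^a)_{0\le a<D,\,1\le j\le d}$. Given $y=Vx+e$ and a set $\mathcal E$ of at most $D$ indices, one can compute in time $d^{O(1)}$ a $D$-sparse $\hat x$ with $\|\hat x\|\le(2d)^{O(D)}\|y\|$. If $|\mathcal E|+2|\mathrm{supp}\,x\setminus\mathcal E|\le D$, then $\|\hat x-x\|\le(2d)^{O(D)}\|e\|$.*

The second is standard compressed sensing, which we use on a small number of exceptional coordinates.

**Lemma 7.** *There are $\gamma>0$ and a matrix $B$ with $N$ columns, at most $\epsilon K$ rows and moderate norm, with the following property. For every $\gamma K$-sparse $w$, $O(j)$ thresholding iterations applied to $Bw+e$ give $\hat w$ with $\|\hat w-w\|\le2^{-j}\|w\|+O(\|e\|)$.*

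- *For $p=2$, one can take $\gamma=c_0\epsilon^2/h$ with $c_0$ a small absolute constant, and $B$ random with failure probability $4e^{-\Omega(\epsilon K)}$.*
- *For $p=1$ and large $K$, $\gamma$ depends only on $\epsilon,h$, the matrix $B$ is explicit with $O(1)$ nonzero entries per column, and an iteration takes $O(N)$ operations.*

*Proof.* Let $s=\lfloor\gamma K\rfloor$. For $p=2$ take independent entries $\pm(\epsilon K)^{-1/2}$. Our choice of $\gamma$ makes $s\log(eN/s)$ a small multiple of $\epsilon K$. With the stated probability, the restricted isometry constant of order $3s$ is then at most $1/2$ [2, Section 9.1], and $\|B\|=O(\sqrt{N/(\epsilon K)})$. Under this condition iterative hard thresholding has the stated guarantee [2, Section 6.3].

For $p=1$ take the adjacency matrix of a bipartite graph of constant left degree $\ell$ in which every set $S$ of at most $3s$ left vertices has at least $0.95\,\ell|S|$ neighbors. For every fixed ratio of the two sides, such graphs are explicit with $s=\Omega(N)$ [19]. Under this condition, median thresholding has the stated guarantee [2, Section 13.4]. ∎

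Put $\xi=\epsilon\gamma/10$. We connect the $2^hL$ blocks of length $m$ to $L$ new vertices, called *checks*.

**Lemma 8.** *There is a bipartite multigraph with block degree $r$ and check degree $2^hr$ such that*

$$\mathrm{edges}(X,Y)\le r(|Y|+\xi L)\tag{8}$$

*for every set $X$ of $L$ blocks and every set $Y$ of checks. A random graph with $r=\lceil(h+3)/\xi^2\rceil$ works with probability at least $1-e^{-L}$. For large $L$ there is also an explicit graph, with $r$ depending only on $h$ and $\xi$.*

*Proof.* Take $r$ independent random assignments of the blocks to the checks, each giving exactly $2^h$ blocks to every check. Hoeffding's inequality for sampling without replacement bounds the failure probability for fixed $X,Y$ by $e^{-2\xi^2rL}$. There are at most $(e2^h)^L2^L\le e^{(h+2)L}$ pairs.

For the explicit version, take the bipartite double cover of a regular graph on $2^hL$ vertices whose normalized nontrivial eigenvalues have modulus at most $\xi2^{-h/2}$ [20]. Merge the right vertices in groups of $2^h$. The expander mixing lemma gives (8). ∎

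Let $m$ be the smallest multiple of $2r/\epsilon$ with $m\ge12rh/\xi$, and put $D=2(1+2\epsilon)m\le d$. In Theorem 1, the numbers $r$, $m$ and $D$ are $\lambda^{O(1)}$.

Each block sends its position $a$ along its edge number $a\bmod r$. Every check thus receives $d$ coordinates, and it applies the $D\times d$ matrix of Lemma 6 to them. The matrix $W$ consists of these $LD$ rows together with $B$. It has moderate norm and at most $(2+5\epsilon)K$ rows.

**Theorem 9.** *There is a moderate $C_1\ge1$ with the following property. Suppose that $0\le q_b\le s_b\le m$, that $\sum_b(2s_b-q_b)\le2(1+\epsilon)K$, and that at most $4hL$ of the $s_b$ are nonzero. Let $w_{\rm tail}$ be the restriction of $w\in\mathbb R^N$ to the positions $a\ge s_b$. From $Ww+e$, the numbers $q_b$ and an integer $j\ge1$, one can compute $\hat w$ with*

$$\|\hat w-w\|\le C_1\left(\|w_{\rm tail}\|+\|e\|+2^{-j}\|w\|\right).$$

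*Proof.* Put $c_b=2s_b-q_b\le2m$. An edge of block $b$ carries cost at most $c_b/r+3$, and it carries none if $s_b=0$. The numbers $c_b/(2(1+\epsilon)m)$ lie in $[0,1]$ and sum to at most $L$. They are therefore dominated by a convex combination of indicators of $L$-element sets. By (8), the cost received by a set $Y$ of checks satisfies

$$\mathrm{cost}(Y)\le2(1+\epsilon)m(|Y|+\xi L)+12rhL\le2(1+\epsilon)m|Y|+4\xi K.$$

Let $Y$ consist of the checks that receive cost greater than $D$. The last inequality gives $2\epsilon m|Y|\le4\xi K$, and hence

$$D|Y|\le\mathrm{cost}(Y)\le5\xi K/\epsilon=\gamma K/2.$$

Run Lemma 6 at every check, with its erased positions as $\mathcal E$. If there are more than $D$ of them, output zero there. Call the assembled vector $w_1$.

Let $J$ be the set of coordinates at checks in $Y$ that have positive cost or lie in the support of $w_1$. Then $|J|\le\mathrm{cost}(Y)+D|Y|\le\gamma K$. At the other coordinates of these checks, $w-w_1=w_{\rm tail}$. At checks outside $Y$, Lemma 6 applies with the tail treated as noise. So for a moderate $C$,

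$$\|(w-w_1)_{J^c}\|\le C(\|w_{\rm tail}\|+\|e\|),\qquad\|(w-w_1)_J\|\le C(\|w\|+\|e\|).$$

Subtract $Bw_1$ from the remaining measurements, estimate $(w-w_1)_J$ by Lemma 7, and add the result to $w_1$. ∎

## 4. The reconstruction algorithm

The constant $C_1$ depends only on $W$, so we may now set

$$R=2^hd/\epsilon,\qquad\delta=1/(8C_1R).$$

Let $T$ act as the matrix of Theorem 5 on each of the $L$ groups of $d$ coordinates, and let $A_0=WT$. The final matrix $A$ is $A_0$ divided by a moderate upper bound on its norm. It is therefore enough to prove the error bounds for $A_0$.

---

**Algorithm 1** Recovery of sparse signals

**Input:** $\mathbf y\ne0$ and an integer $n$. (For $\mathbf y=0$ return $0$.)
**Output:** an estimate $\hat{\mathbf x}$.

1. Set $z^{(0)}=0$ and $E_0=16C_1\|\mathbf y\|$.
2. For $i=0,\dots,n-1$, put $E_i=2^{-i}E_0$ and $\eta=RE_iN^{-1/p}$, and do the following.
   - Run the predictor on each group of $z^{(i)}$ with tolerance $\eta$, obtaining $\hat z$ and $(q_b)$.
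   - Clip each entry of $\hat z$ to within $\eta$ of the corresponding entry of $z^{(i)}$.
   - Apply Theorem 9 to $\mathbf y-W\hat z$ with $j=\lceil\log_2(2/\delta)\rceil$, and set $z^{(i+1)}=\hat z+\hat w$.
3. For $0\le i\le n$, let $\mathbf x^{(i)}$ keep the $K$ entries of $T^{-1}z^{(i)}$ of largest modulus.
4. Return the $\mathbf x^{(i)}$ that minimizes $\|\mathbf y-A_0\mathbf x^{(i)}\|$.

---

**Lemma 10.** *Run step 2 with any $E_0>0$. Let $\mathbf x$ be $K$-sparse with $\|\mathbf y-A_0\mathbf x\|\le\nu$. If $\|z^{(i)}-T\mathbf x\|\le E_i$ and $E_i\ge4C_1\nu$, then $\|z^{(i+1)}-T\mathbf x\|\le E_i/2$.*

*Proof.* At most $N/R^p\le\epsilon K/d$ entries of $z^{(i)}-T\mathbf x$ exceed $\eta$ in modulus. The groups containing them hold at most $\epsilon L$ blocks, and for these blocks we put $s_b=m$. On all other groups we take $s_b$ from Theorem 5; there, clipping does not increase any error.

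The total cost is at most $2K+2\epsilon K$, and at most $(1+2h+\epsilon)L\le4hL$ of the $s_b$ are nonzero. The vector $w=T\mathbf x-\hat z$ satisfies $\|w_{\rm tail}\|\le N^{1/p}\delta\eta=\delta RE_i$, and clipping ensures $\|w\|\le2RE_i$. Theorem 9 gives an error of at most $C_1(2\delta RE_i+\nu)\le E_i/2$. ∎

*Proof of Theorems 1 and 2.* We first show that all $K$-sparse $\mathbf x,\mathbf x'$ satisfy

$$\|T(\mathbf x-\mathbf x')\|\le8C_1\|A_0(\mathbf x-\mathbf x')\|.\tag{9}$$

Take $\mathbf y=A_0\mathbf x$, any $\nu>\|A_0(\mathbf x-\mathbf x')\|$, and $E_0>\max(\|T\mathbf x\|,\|T\mathbf x'\|)$. By Lemma 10, the first iterate with $E_i<4C_1\nu$ is within $4C_1\nu$ of both $T\mathbf x$ and $T\mathbf x'$. This gives (9).

Now let $\mathbf x$ be $K$-sparse and $\nu=\|\mathbf y-A_0\mathbf x\|$. By (9), $\|T\mathbf x\|\le8C_1(\|\mathbf y\|+\nu)$. If $\nu\le\|\mathbf y\|$, this is at most the $E_0$ of Algorithm 1, and Lemma 10 applies until $E_i<4C_1\nu$ or $i=n$. Otherwise $z^{(0)}$ is already within $16C_1\nu$ of $T\mathbf x$. In both cases some $i\le n$ has

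$$\|z^{(i)}-T\mathbf x\|\le16C_1(\nu+2^{-n}\|\mathbf y\|).$$

For this $i$, step 3 gives $\|\mathbf x^{(i)}-\mathbf x\|\le2\|T^{-1}z^{(i)}-\mathbf x\|$, and step 4 gives $\|A_0(\hat{\mathbf x}-\mathbf x)\|\le2\nu+\|A_0(\mathbf x^{(i)}-\mathbf x)\|$. The norms of $W$, $T$ and $T^{-1}$ are moderate, so (9) yields the required bound. For a general signal, apply this to its best $K$-term approximation and absorb the remainder into the noise.

It remains to remove (7). If $K\ge m/\epsilon$, round $K$ up to a multiple of $m$ and pad the signal with zeros. The number of rows is at most $(2+5\epsilon)(1+\epsilon)K\le(2+8\epsilon)K$. The failure probability is at most $e^{-L}+4e^{-\Omega(\epsilon K)}$. This has the stated form because $L\ge8$ and $\epsilon K\ge m\ge1/c_0$.

The case $K<m/\epsilon$ arises only in Theorem 1. There we use Lemma 6 directly, with $d=N$ and $D=2K$. Since $K=\lambda^{O(1)}$ and $N\le2^hK$, the constant $(2N)^{O(K)}$ is moderate.

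When Algorithm 1 is used, $m$, $d$ and $j$ are at most $N^{O(1)}$, so a round takes $N^{O(1)}$ operations. In Theorem 2 they are constants, and a round takes $O(N)$ operations. ∎

## 5. List reconstruction

We now prove Theorem 3. All parameters are chosen afresh, and constants may depend on $\alpha,\beta$. Let $1/\epsilon$ be an integer with $9\epsilon\le\alpha-\beta$. Round $\beta$ up to a multiple of $\epsilon$ and put $\beta'=\beta+\epsilon$. We use two lemmas, which are proved in Appendix B. In the first, $V_a$ denotes the first $a$ rows of $V$, and $\ell(q)=(q/\epsilon)^{(q+1)/\epsilon}$.

**Lemma 11.** *Fix $q$ and $d$. For all $d\times d$ matrices $V$ outside a proper algebraic subset, every $a$ columns of each $V_a$ are independent, and there is $C_V$ with the following property. Let $a\le d$, $y\in\mathbb R^a$, $\eta>0$, and lists $\mathcal L_1,\dots,\mathcal L_d$ of $q$ reals each be given. Call $z$ admissible if $\|V_az-y\|_\infty\le\eta$ and $\mathrm{dist}(z_j,\mathcal L_j)\le\eta$ for all but at most $a-\epsilon d$ indices $j$. One can compute, in time depending only on $q,d$, at most $\ell(q)$ admissible vectors such that every admissible vector is within $\ell_\infty$ distance $C_V\eta$ of one of them.*

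**Lemma 12.** *Let $G$ be an $L\times L$ doubly stochastic matrix with second singular value $\psi\le\xi^2/(2\ell^2)$. Let $S$ be a matrix indexed by $[L]\times[\ell]$ with $0\le S_{(i,f),(v,g)}\le G_{iv}$. Then $\|S\|_{2\to2}\le\ell$, and at most $2\ell^2/\xi^2$ singular values of $S$ exceed $\xi$.*

### 5.1. The matrix and one round of decoding

Take an explicit $B$ as in Lemma 7, with at most $\epsilon N$ rows, that recovers $\gamma N$-sparse vectors. Put $q=\ell(1)/\epsilon$ and $\ell=\ell(q)$. Choose $\xi\le\epsilon$ with $\xi+17\xi^2/\epsilon^2\le\gamma$. Choose a degree $r$ for which [20] gives bipartite graphs with normalized second singular value $\psi\le\xi^2/(2\ell^2)$. Put $d=r/\epsilon$, and pad so that $N=Ld$. Fix a rational $V$ satisfying Lemma 11 for lists of sizes $1$ and $q$.

Let $T$ act as $\Delta_tV$ on each of the $L$ groups of $d$ coordinates; the constant $t\in(0,1)$ is chosen last. Join the groups to $L$ checks by the $r$-regular graph, and send position $a$ along edge $a\bmod r$. Each check applies $V_D$, where $D=(\beta'+5\epsilon)d$. These rows together with $B$ form $W$, and $A_0=WT$. For large $N$ there are at most $\alpha N$ rows.

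**Lemma 13.** *There are constants $\Gamma$ and $C_2$, independent of $t$, with the following property. Given $\mathbf y$, $\tilde z$, $E>0$ and $\nu\ge0$, one can compute at most $\Gamma$ vectors in polynomial time. For every $\beta'N$-sparse $\mathbf x$ with $\|T\mathbf x-\tilde z\|_1\le E$ and $\|A_0\mathbf x-\mathbf y\|_1\le\nu$, one of them is within $\ell_1$ distance $C_2(tE+\nu)$ of $T\mathbf x$.*

*Proof.* Put $\eta=E/(\xi L)$. For each group $i$ and each positive multiple $a<d$ of $\epsilon d$, apply Lemma 11 to the first $a$ entries of $\Delta_t^{-1}\tilde z_i$, with lists $\{0\}$ and tolerance $\eta t^{1-a}$. Each output $x'$ gives a *hypothesis* $(a,\Delta_tVx')$. Add the hypothesis $(d,0)$. Each group now has at most $q$ hypotheses.

Let $\eta'=C_V\|V\|_{\infty\to\infty}t\eta+\nu/(\xi L)$. Call a hypothesis $(a,z')$ *correct* if $z'$ is within $\eta'$ of $T\mathbf x$ from position $a$ on. All but $\xi L$ groups have error at most $\eta$ in every entry of $\tilde z$. If such a group contains $k_i$ nonzero entries of $\mathbf x$, Lemma 11 gives it a correct hypothesis with $a_i\le k_i+2\epsilon d$. On the remaining groups use $(d,0)$. This selects one correct hypothesis per group, with $\sum_ia_i\le(\beta'+3\epsilon)N$.

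Every edge of group $i$ carries exactly $a_i/r$ of its first $a_i$ positions. Call a check *good* if it receives at most $D-\epsilon d$ such positions and its measurement noise is at most $\nu/(\xi L)$. By the inequalities of Chebyshev and Markov, at most $(\psi^2/\epsilon^2+\xi)L$ checks are not good.

At every check apply Lemma 11 with $a=D$, tolerance $\eta'$, and the values proposed by all hypotheses as lists. This gives at most $\ell$ *candidates*. At a good check the true vector is admissible, so some candidate is within $C_V\eta'$ of it.

Say that a hypothesis $(a,z')$ and a candidate *agree* on an edge if they differ by at most $(C_V+1)\eta'$ at all positions from $a$ on that the edge carries. For each hypothesis and candidate, let the corresponding entry of $S$ be the number of edges on which they agree, divided by $r$. Pad $S$ with zeros so that Lemma 12 applies. Let $f$ be the indicator vector of the selected correct hypotheses. We call the entries of $S^{\mathsf T}f$ the *scores* of the candidates.

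At a good check, a candidate within $C_V\eta'$ of the truth has score one. Conversely, a candidate of score at least $1-\epsilon$ is within $O(\eta')$ of the truth outside a set of at most $D$ coordinates. Its measurements are within $2\eta'$ of the true ones, and any $D$ columns of $V_D$ are independent. It is therefore within $O(\eta')$ everywhere.

The decoder does not know $f$, but it knows that $\|f\|_2=\sqrt L$. By Lemma 12, the image under $S^{\mathsf T}$ of the ball of this radius has a $2\xi\sqrt L$-net whose size $\Gamma$ depends only on $\ell,\xi$. Such a net can be computed from an approximate singular value decomposition. For each net point, choose at every check the candidate with the largest estimated score, or zero if there is none.

For the net point nearest to $S^{\mathsf T}f$, at most $16\xi^2L/\epsilon^2$ checks have a score misestimated by more than $\epsilon/2$. The assembled vector is therefore within $O(\eta')$ of $T\mathbf x$ outside at most $\gamma N$ coordinates. Clip its entries to within $E$ of $\tilde z$, and correct the exceptional coordinates with $B$ as in Theorem 9, using $O(\log(N/t))$ iterations. The final error is $O(N\eta'+tE+\nu)=O(tE+\nu)$. ∎

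### 5.2. Bounding the list

*Proof of Theorem 3.* As before, it suffices to treat $A_0$ and exactly $K$-sparse signals. All norms are $\ell_1$ norms. We take $t$ small in terms of $\Gamma$, $C_2$ and a constant bound on $\|W\|$.

Let $w\ne0$ be $\beta'N$-sparse. Apply Lemma 13 with $\mathbf y=0$, $\tilde z=0$, $E=\|Tw\|$ and $\nu=\|A_0w\|$. The segment from $0$ to $Tw$ is covered by $\Gamma$ balls of radius $C_2(tE+\nu)$. For $t\le1/(4\Gamma C_2)$ this implies

$$\|Tw\|\le4\Gamma C_2\|A_0w\|.\tag{10}$$

Next we prove a packing bound. Let $\nu'>0$, and let $X$ be a finite set of $K$-sparse vectors with $\|A_0\mathbf x-\mathbf y\|\le\nu'$ whose images under $T$ are at least $16C_2\nu'$ apart. We claim that $|X|=O(1)$.

Take $t\le1/(16C_2)$. By Lemma 13, any subset of $X$ whose image has diameter $E>0$ splits into $\Gamma$ parts whose images have diameter at most $E/4$. Pass repeatedly to the largest part until a single vector $\mathbf x$ remains. This takes at least $\log_\Gamma|X|$ steps. A step with diameter $E$ supplies $\mathbf x'\in X$ with $E/2\le\|T(\mathbf x-\mathbf x')\|\le E$. Write $w=\mathbf x-\mathbf x'$ and $\tau=\|w\|/N$.

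Fix a small constant $c'>0$. Suppose that fewer than $\epsilon N/2$ entries of $\mathbf x$ have modulus in $[c'\tau,2\tau/\epsilon]$. Outside the support of $\mathbf x'$ we have $w=\mathbf x$, and at most $\epsilon N/2$ entries of $w$ exceed $2\tau/\epsilon$ in modulus. So $w$ is within $c'\|w\|$ of a $\beta'N$-sparse vector. Now (10) gives $\|w\|=O(\nu'+c'\|w\|)$, and for small $c'$ we conclude that $E=O(\nu')$. Only $O(1)$ steps have such a diameter.

At every other step, at least $\epsilon N/2$ entries of $\mathbf x$ have modulus in $[c'\tau,2\tau/\epsilon]$. Since $\tau$ is comparable to $E/N$ and $E$ decreases geometrically, each entry is counted at $O(1)$ steps. The number of steps is thus bounded, and the claim follows.

The decoder maintains a list of centers such that $T\mathbf x$ is within $E$ of a center for every $K$-sparse $\mathbf x$ with $\|A_0\mathbf x-\mathbf y\|\le\nu$. By (10) it may start from the center $0$ with $E=4\Gamma C_2(\|\mathbf y\|+\nu)$. While $tE\ge\nu$, it does the following.

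1. Apply Lemma 13 at every center.
2. Replace each output by a nearest vector $T\mathbf x'$ with $\mathbf x'$ $K$-sparse. This is done by trying all supports within each group and using dynamic programming over the groups.
3. Discard the vectors with $\|A_0\mathbf x'-\mathbf y\|>\nu':=(4C_2\|W\|+1)tE$.
4. Keep a maximal $16C_2\nu'$-separated subset as the new centers, and halve $E$.

After step 2, every solution has $T\mathbf x$ within $4C_2tE$ of a vector that survives step 3. After step 4 the distance to a center is at most $4C_2tE+16C_2\nu'$, which is at most $E/2$ for small $t$. The packing bound keeps the list of constant size. After $O(\log(2+\|\mathbf y\|/\nu))$ rounds we have $E<\nu/t$, and we return the centers multiplied by $T^{-1}$. ∎

## 6. Conclusion

At every fixed undersampling ratio, requiring efficiency and stability for all signals does not lower the sparsity that can be reconstructed. The threshold is $\beta=\alpha/2$ for unique reconstruction and $\beta=\alpha$ for reconstruction up to a bounded list.

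Our constants are very large, and the algorithms are not practical as they stand. Two questions remain open. The first is whether the amplification in Theorem 1 can be made polynomial in $N/K$, like the lower bound of Section 1.2. The second is whether these thresholds can be reached efficiently when $A$ has independent Gaussian entries, since our proofs depend on designing the matrix.

## A. Decoding a short Vandermonde system

*Proof of Lemma 6.* Write $\theta_j=j/d$ and let $C$ denote quantities of size $(2d)^{O(D)}$. By Lagrange interpolation, every square Vandermonde matrix of order at most $D+1$ on these nodes has an inverse of norm at most $C$.

Let $Q=\prod_{j\in\mathcal E}(\zeta-\theta_j)$ and $k=\lfloor(D-|\mathcal E|)/2\rfloor$. Solve the $k$ homogeneous equations

$$\sum_{b=0}^kR_b(Q\circ y)_{a+b}=0,\qquad0\le a<k,$$

with the normalization $\max_b|R_b|=1$. Let $F$ consist of $k$ indices at which $|R(\theta_j)|$ is smallest. Output the vector supported on $\mathcal E\cup F$ that matches the first $|\mathcal E\cup F|$ entries of $y$. It is $D$-sparse and has norm at most $C\|y\|$.

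Under the hypothesis, the vector $(x_jQ(\theta_j)R(\theta_j))_j$ is $k$-sparse, and its first $k$ moments are bounded by $C\|e\|$. Hence so are its entries.

Let $j\notin\mathcal E\cup F$. Then $|Q(\theta_j)|\ge d^{-D}$. The values of $R$ on $F\cup\{j\}$ determine $R$, and the one at $j$ is the largest in modulus, so $|R(\theta_j)|\ge1/C$. Therefore $|x_j|\le C\|e\|$. Treating these entries as noise in the final square system completes the proof. ∎

## B. Local lists and singular values

The exact case of Lemma 11 is a real version of the list-recovery bound of [21], and uses the sampling argument of [22]. Lemma 12 is a version of the local-to-global argument of [23].

*Proof of Lemma 11.* Independence of columns holds generically. First let $\eta=0$, and put $s=(q+1)/\epsilon$. As the lists vary, the $(s+1)$-tuples of vectors satisfying the list condition lie in finitely many subspaces of dimension at most

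$$qd+(s+1)(a-\epsilon d)<sa.$$

If such a tuple is affinely independent, requiring $V_a$ to be constant on it imposes $sa$ independent linear conditions on $V$. By counting dimensions, for generic $V$ the admissible vectors always have an affine hull of dimension less than $s$.

Fix an admissible $z$ and let $J=\{j:z_j\in\mathcal L_j\}$, so that $|J|\ge\epsilon d$. Every nonzero vector in $\ker V_a$ has more than $a$ nonzero entries, and at least $\epsilon d$ of them lie in $J$. Draw $s$ independent uniform indices. With probability at least $\epsilon^s$, they all lie in $J$ and each one lowers the dimension of the part of the hull agreeing with $z$ so far, until only $z$ remains. Any one sequence of indices determines at most $q^s$ vectors in this way. There are thus at most $(q/\epsilon)^s=\ell(q)$ admissible vectors.

Now let $\eta>0$. A *pattern* declares at most $a-\epsilon d$ coordinates free and assigns a position in $\mathcal L_j$ to every other coordinate $j$. Fix $\ell(q)+1$ patterns. The tuples $(z^0,\dots,z^{\ell(q)},y,\mathcal L_1,\dots,\mathcal L_d)$ that satisfy the corresponding exact equations form a linear space. By the exact case it is covered by the subspaces $\{z^i=z^{i'}\}$, $i\ne i'$, and so it lies in one of them.

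For that pair, $z^i-z^{i'}$ is a linear function of the residuals of the equations. There are finitely many choices of patterns. Hence there is $C_0$ such that among any $\ell(q)+1$ admissible vectors, two are within $C_0\eta$.

For each pattern, find an admissible vector by linear programming if one exists. Keep a maximal subset with mutual distances greater than $C_0\eta$. Two admissible vectors with the same pattern are within $O(\eta)$ of each other, by independence of columns. The subset therefore has the required covering property. ∎

*Proof of Lemma 12.* Let $\hat G$ be the tensor product of $G$ with the $\ell\times\ell$ all-ones matrix. Then $0\le S\le\hat G$ entrywise, and $\|S\|_{2\to2}\le\|\hat G\|_{2\to2}=\ell$.

Suppose that $k\ge1$ singular values exceed $\xi$. Let $u_a,w_b\in\mathbb R^k$ be the rows of the matrices of corresponding left and right singular vectors, omitting zero rows. Put $X_a=u_au_a^{\mathsf T}/\|u_a\|_2$ and $Y_b=w_bw_b^{\mathsf T}/\|w_b\|_2$. By Cauchy–Schwarz,

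$$(\xi k)^2\le\Big(\sum_{a,b}\hat G_{ab}|\langle u_a,w_b\rangle|\Big)^2\le\Big(\sum_{a,b}\hat G_{ab}\|u_a\|_2\|w_b\|_2\Big)\Big(\sum_{a,b}\hat G_{ab}\langle X_a,Y_b\rangle\Big).$$

The first factor is at most $\ell k$. The matrix $\hat G$ is within $\psi\ell$ in norm of the matrix with all entries $1/L$, and $\sum_a\|X_a\|_F^2=\sum_b\|Y_b\|_F^2=k$. So the second factor is at most

$$\psi\ell k+L^{-1}\Big\|\sum_aX_a\Big\|_F\Big\|\sum_bY_b\Big\|_F.$$

Since $\sum_au_au_a^{\mathsf T}=I$, the inequality of arithmetic and geometric means gives

$$\Big\|\sum_aX_a\Big\|_F^2=\sum_{a,a'}\frac{\langle u_a,u_{a'}\rangle^2}{\|u_a\|_2\|u_{a'}\|_2}\le\sum_{a,a'}\frac{\langle u_a,u_{a'}\rangle^2}{\|u_a\|_2^2}\le\ell L,$$

and likewise for the $Y_b$. Thus $\xi^2k\le\ell^2(\psi k+1)\le\xi^2k/2+\ell^2$, which proves the lemma. ∎
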